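\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\nn}{\mathfrak n}
\newcommand{\tO}{\widetilde O}
\newcommand{\one}{\mathbf 1}
\newcommand{\lem}[1]{\medskip\noindent{\bf Lemma #1.}}
\newcommand{\pf}{\smallskip\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}
\begin{document}

\title{OVERLAP OF DIRECTED POLYMERS AT AND ABOVE $T_c$:\\
A RIGOROUS RENORMALIZATION APPROACH}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of the overlap $q_n$ of two directed polymers of length $n$ in the same Gaussian medium, for every transverse dimension $d\ge3$ and every inverse temperature $\beta\le\beta_c$. We prove that $q_n\asymp n^{-1}\min\{\log n,(\beta_c-\beta)^{-1/2}\}$. The critical overlap exponent is therefore $\Sigma=-1$ in all these dimensions, with a logarithmic correction. The mean number of contacts diverges with exponent $1/2$ as $T_c$ is approached from above.
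\end{abstract}
\maketitle

Two copies of a disordered system, placed in the same sample, compete for the same favorable regions. Their overlap measures how far they share these regions, and it is the natural order parameter of a glassy phase. It is hardest to compute at the transition, where its mean can be carried by rare samples.

For a directed polymer the overlap is the density of contacts of two chains. M\'ezard studied it numerically in $1+1$ dimensions \cite{mez}. Mukherji \cite{muk} used a one loop renormalization group to predict $q_n\sim n^\Sigma$ at $T_c$ for $d>2$, with $\Sigma=d(d-1)/[z(3-2d)]$; see also Ref.~\cite{mb}. With the diffusive value $z=2$ this gives $\Sigma=-1$ for $d=3$. For $d\ge4$ it gives $\Sigma<-1$, which cannot hold, since chains tied at one end have $q_n\ge c/n$.

More is now known about the transition itself. For $d\ge3$ there is a diffusive weak disorder phase \cite{weak}, and Junk and Lacoin showed that it includes $\beta_c$ \cite{sharp}. Below $T_c$ the limiting overlap vanishes faster than any power of $\beta-\beta_c$ \cite{lac}. The closest work to ours is Ref.~\cite{near}, which uses the critical overlap to bound the free energy. It places the width of the critical window between $(\log n)^{-4}$ and $(\log n)^{-1}$, up to powers of $\log\log n$. To our knowledge the order of $q_n$ at $T_c$ has not been determined.

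We use the standard lattice model. Let $X$ be the simple random walk on $\mathbb Z^d$, with transition matrix $P$, and put $P_k(x)=P^k(0,x)$. The site $(k,x)$ of layer $k\in\mathbb Z$ has weight $\zeta(k,x)=e^{\beta\omega(k,x)-\beta^2/2}$, where the $\omega(k,x)$ are independent standard Gaussians with law $\PP$. Define
\[
T_{m,n}(x,y)=E\Big[\prod_{k=m+1}^n\zeta(k,X_k);\,X_n=y\,\Big|\,X_m=x\Big],\quad
\hat W_n=T_{0,n}(0,\cdot),\quad W_n=\sum_y\hat W_n(y).
\]
Then $\lim W_n>0$ almost surely if and only if $\beta\le\beta_c$, where $0<\beta_c<\infty$ \cite{weak,sharp}. If $W_n(k,x)$ is the weight of the paths through $(k,x)$, the overlap is
\[
q_n(\beta)=\frac1n\sum_{k=1}^n\E J_{k,n},\qquad J_{k,n}=\sum_x\frac{W_n(k,x)^2}{W_n^2}.
\]
As in Ref.~\cite{muk}, $nq_n$ is the response of the quenched free energy of two chains to a weak contact repulsion.

\medskip\noindent{\bf Theorem.} {\it Let $d\ge3$. There are $c,C>0$, depending only on $d$, such that for all $n\ge2$ and $0\le\beta\le\beta_c$,}
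\begin{equation}
c\le\frac{n\,q_n(\beta)}{\min\{\log n,(\beta_c-\beta)^{-1/2}\}}\le C.\label{main}
\end{equation}

Our approach is to mark one site and to ask, scale by scale, whether it still carries a finite share of the weight of its surroundings. This leads to an approximate recursion of the kind studied by Collet, Eckmann, Glaser and Martin and by Derrida and Retaux \cite{dr}. The conserved quantity below is the analogue of their criticality condition, and the contacts play the role of the open paths of Ref.~\cite{chen}. The main work is to derive the recursion for the polymer with summable errors.

Put $p=1+2/d$, $M_a(n)=\E W_n^a$, $M=M_p$ and $M_\infty=\sup_nM(n)$. A superscript $c$ denotes the value at $\beta_c$. Unless stated otherwise $\beta\in[\beta_c/2,\beta_c]$, and all estimates are uniform in $\beta$. We use three results of Junk and Lacoin.

(A) For $n\ge3$, $c\log n/\log\log n\le M^c(n)\le e^{C(\log\log n)^2}$ \cite[Thm.~2.3]{near}.

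(B) For $u\ge1$ and $\tau_u=\inf\{n:W_n\ge u\}$, we have $\PP(\tau_u<\infty)\le Cu^{-p}$ and $\E[W_{\tau_u}^4\mid\tau_u<\infty]\le Cu^4$ \cite[Prop.~3.5, Thm.~3.6]{near}.

(C) Let $W^*_m(n,y)$ be the partition function of a chain running backward from $(n,y)$ through the layers $n,\dots,n-m$. If $w,m\to\infty$ with $w+m<n$, then
\[
\sup_y\E\big|\hat W_n(y)-W_wP_n(y)W^*_m(n,y)\big|=o(n^{-d/2})
\]
\cite[Thm.~1]{llt}. Both terms have mean $P_n(y)$, so the sum of these errors over $y$ also tends to zero.

We write $|\nu|$ and $|\nu|_a$ for the $\ell^1$ and $\ell^a$ norms of a signed measure, and $\|\nu\|_a$ for the $L^a(\PP)$ norm of $|\nu|$. Put $W_n^\nu=\nu T_{0,n}\one$. If $\nu$ is independent of $T_{m,n}$, Minkowski's inequality gives $\|\nu T_{m,n}\|_a\le\|\nu\|_a\|W_{n-m}\|_a$.

Integrating out layers, or lowering $\beta$, replaces the path weights by conditional expectations. We call this {\it averaging}. It lowers the mean of any convex functional, and we note that $x^2y^{a-2}$ is jointly convex for $1\le a\le2$. For $1<a\le2$ we also use the inequalities \cite{mart}
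\begin{equation}
\E\Big|\sum_id_i\Big|^a\le2\sum_i\E|d_i|^a,\qquad
(a-1)\|U-\bar U\|_a^2\le\|U\|_a^2-\|\bar U\|_a^2,\label{mart}
\end{equation}
where the $d_i$ are martingale differences and $\bar U$ is a conditional expectation of $U$.

Since $\log W_n^\nu$ is convex in $\omega$ for $\nu\ge0$, Ehrhard's inequality shows, as in Ref.~\cite{ehr}, that
\begin{equation}
s\mapsto\mathcal N^{-1}\big(\PP(\log W_n^\nu\le s)\big)\quad\text{is concave},\label{ehr}
\end{equation}
where $\mathcal N$ is the normal distribution function. We have $\PP(W_n\le4)\ge3/4$ and $\PP(W_n\le c)\le1/2$ for all $n$. Hence $\sup_n\E W_n^{-2}\le C$. By Jensen's inequality the same holds for $W_n^\nu$ whenever $\nu$ is a probability.

\lem1 {\it If $0\le s\le c/M(n)$, then $M_{p+s}(n)\le CM(n)$. If $0<s\le1/d$, then $c\min\{M(n),1/s\}\le M_{p-s}(n)\le C/s$.}

\pf We stop at $\tau_u$, as in Ref.~\cite{tail}. Put $\varpi(u)=u^p\PP(\tau_u\le n)$. By (B) and the Cauchy--Schwarz inequality, for $1\le a\le2$,
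\[
M_a(n)\le\E[W_n^a;\tau_u>n]+Cu^{a-p}\varpi(u)^{1/2}M_a(n).
\]
Doob's inequality gives $\int_1^\infty\varpi(u)\,du/u\le CM(n)$. So some $u\le e^{C'M(n)}$ has $C\varpi(u)^{1/2}\le1/4$. Taking $a=p+s$ with $u^s\le2$ proves the first claim.

For $a=p$ the first term is at most $1+C\log u$. So when $M(n)$ is large, $\varpi(u)\ge c$ for all $u\le e^{cM(n)}$, and Doob's inequality gives the lower bound on $M_{p-s}$. Otherwise $M_{p-s}\ge1$ suffices. The upper bound follows from (B).\epf

Thus, under the law tilted by $W_n^p$, the variable $\log W_n$ has exponential tails on the scale $M(n)$. Its mean is at least $s^{-1}\log(M/M_{p-s})$, so the mean is of order $M(n)$ when $M(n)$ is large.

We measure {\it scales} by the logarithm of the diffusive volume. Put $t_h=2\lceil e^{2h/d}\rceil$ and $M_a[h]=M_a(t_h)$. Let $B_h$ be the set of even sites within distance $\sqrt{t_h}$ of the origin, so that $|B_h|\asymp e^h$. Throughout, $\ell$ is large and all scales lie in $[\ell/20,10\ell]$. Put
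\[
L=t_{20\ell},\quad r=\ell M^c(L),\quad\Lambda=(\log\ell)^3,\quad\Delta=(\log\ell)^7,\quad\eta=\ell^{-1/4},\quad p'=p-1/\ell.
\]
A quantity is {\it tame} if it is at most $e^{C(\log\ell)^2}$. By (A), $r$ is tame. A quantity is {\it negligible}, written $\nn$, if it is $O(e^{-c\Lambda})$. The symbol $\tO$ allows a power of $\log\ell$.

If $n\le L$, $0\le U\le W_n$ and $\E U\le Ce^{-cr^2}$, then interpolation with Lemma 1 gives $\|U\|_p\le Ce^{-c\ell^2}$. At this cost we may discard the paths that move farther than $r\sqrt m$ during a given $m$ steps. We call this {\it confinement}.

The first step is to show that a short stretch of disorder can be removed. The next proof is a quantitative version of the recursion in Ref.~\cite{llt}.

\lem2 {\it Put $K_a(n)=\E|\hat W_n|_a^a$. For $n\le L$ and $a\in\{p,p'\}$, the product $nK_a(n)$ is tame.}

\pf Since $K_1=1$, interpolation reduces the claim to $a=p$. Write $M=M(L)$ and $\epsilon=r^{-b}$, with $b$ a large constant. For $n\le\epsilon^{-3}$ use $K_p\le M$. Otherwise put $w=\lfloor\epsilon^2n\rfloor$ and $w'=\lfloor\epsilon n\rfloor$. Choose $m\in[n/4,n/2]$ with $M(m)-M(m-w')\le C\epsilon M$.

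Confine the paths during $(m,m+w]$, and sort them by the cube $B$ of side $\lceil r\sqrt w\rceil$ that contains $X_m$. Given the other layers, the contributions of the cubes fall into $3^d$ families of independent variables. Let $\bar W_n$ be $\hat W_n$ averaged over $(m,m+w]$. Then Eq.~\eqref{mart} gives
\[
K_p(n)\le C\E|\bar W_n|_p^p+CK_p(n-m)\,\E\sum_B\hat W_m(B)^p+Ce^{-c\ell^2}.
\]
Jensen's inequality in each column of $T$, with translation invariance, gives $\E|\nu T|_p^p\le CM|\nu|_p^p$. Hence $\E|\bar W_n|_p^p\le CM^2|P_w|_p^p\le CM^2/w$.

Now write $\hat W_m(B)=(\hat W_{m-w'}P^{w'})(B)+e(B)$. The first term is at most $C(r^2\epsilon)^{d/2}W_{m-w'}$. Reveal the sites one at a time, in order of increasing layer. Each increment of the vector $e$ is the increment of the total mass times a probability vector. Burkholder's inequality for Hilbert valued subordinate martingales \cite{mart} and Eq.~\eqref{mart} give
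\[
\big\|\max_B|e(B)|\big\|_p\le C\|W_m-W_{m-w'}\|_p\le C\epsilon^{1/2}M^{1/p}.
\]
So $\E\sum_B\hat W_m(B)^p\le CM(r^2\epsilon)^{(p-1)/2}$. For large $b$ we obtain $nK_p(n)\le CM^2\epsilon^{-2}+\frac12\max_{k<n}kK_p(k)$, and induction finishes the proof.\epf

For a fixed signed measure $\nu$,
\[
\nu(T_{0,N}-P^wT_{w,N})=\sum_{k=1}^w\sum_x(\nu P^k)(x)\,(\zeta(k,x)-1)\,T_{k,N}(x,\cdot).
\]
This is a sum of martingale differences in reverse time. Therefore
\begin{align}
\E|\nu(T_{0,N}-P^wT_{w,N})\one|^a&\le Cw|\nu|_a^aM_a(N),\label{gap}\\
\|\nu(T_{0,N}-P^wT_{w,N})\|_p^p&\le(\text{tame})\,w|\nu|_p^p+\nn|\nu|^p.\label{gaptv}
\end{align}
In the second line $2w\le N\le L$, and $\nu$ is supported within $r\sqrt N$ of the origin. It follows from Lemma 2, confinement, and H\"older's inequality on a ball of radius $2r\sqrt N$.

Let $S_{m,N}$ be $W_N$ averaged over the first $m$ layers, and put $G_a(m,N)=\E S_{m,N}^a$. Take $a\in\{p,p'\}$, $t=t_h$, $w=t_{h-\Lambda}$ and any $N\ge t+w$. By Eq.~\eqref{gap} and Lemma 2,
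\begin{equation}
\Big\|W_N-\sum_y\hat W_t(y)S^y\Big\|_a\le\nn\|W_N\|_a,\qquad S^y=(P^wT_{t+w,N}\one)(y).\label{cut}
\end{equation}
Here $\E(S^y)^a\le G_a(w,N)$. Suppose that $y$ is even, $|y|\le r\sqrt t$ and $N\ge t_{h+\Lambda}$. Averaging $S^y$ up to time $t_{h+\Lambda}$ gives $S_{t_{h+\Lambda},N}$ with error $\nn\|W_N\|_a$, because the two heat kernels differ by $\nn$ in $\ell^1$. These two facts give, for all $N\ge t_h$,
\begin{equation}
(1-\nn)\frac{M_a(N)}{M_a[h+\Lambda]}\le G_a(t_h,N)\le(1+\nn)\frac{M_a(N)}{M_a[h-\Lambda]}.\label{fact}
\end{equation}

Next we show that the chain forgets its starting point. Put $\mu_k=\hat W_k/W_k$ and $\mu_k^\nu=\nu T_{0,k}/W_k^\nu$.

\lem3 {\it If $\nu$ is a probability on $B_h$ and $t_{h+\Delta}\le k\le L$, then $\|W_k(\mu_k-\mu_k^\nu)\|_p=\nn$.}

\pf Put $h_i=h+2i\Lambda$, and let $\delta_i=W_k(\mu_k-\mu^\nu_k)$ at $k=t_{h_i}$. With $k+n=t_{h_{i+1}}$,
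\[
\delta_{i+1}=\delta_iT_{k,k+n}-(\delta_iT_{k,k+n}\one)\,\mu^\nu_{k+n},\qquad\text{so}\qquad|\delta_{i+1}|\le2|\delta_iT_{k,k+n}|.
\]
By confinement and the negative moments of $W_k^\nu$, the part of $\delta_i$ beyond distance $2r\sqrt k$ is negligible.

Put $m=t_{h_i-\Lambda}$ and $w=t_{h_{i-1}}$. Given the first $k-m$ layers, Lemma 2 and the negative moments show that $\min\{1,w|\mu_k^\nu|_p^p\}$ has negligible mean. The same is true for $\mu_k$. Also $\|W_k-W_{k-m}\|_p=\nn$ by Eq.~\eqref{gap}. Hence $\E\min\{|\delta_i|^p,w|\delta_i|_p^p\}=\nn$. By Eq.~\eqref{gaptv} we may replace $T_{k,k+n}$ by $\mathcal T=P^wT_{k+w,k+n}$. As $\delta_i$ has total mass zero,
\[
\|\delta_{i+1}\|_p\le2\epsilon_i\|\delta_i\|_p+\nn,\qquad
\epsilon_i=\max_{z\text{ even},\,|z|\le2r\sqrt k}\|\mathcal T(z,\cdot)-\mathcal T(0,\cdot)\|_p .
\]

Averaging (C) over the first $w$ layers shows that these differences tend to zero in $L^1$. Put $G_i=G_p(w,n)$. Since $\E[S_{w,n}^p;S_{w,n}>2]\le C(G_i-1)$, we get $\epsilon_i^p\le o(1)+C(G_i-1)$. By Eq.~\eqref{fact}, $\prod_{i\le\Lambda}G_i$ is tame. So $2\epsilon_i\le1/2$ except for $O((\log\ell)^2)$ indices, whose joint contribution is tame. After $\lceil\Lambda\rceil$ steps $\|\delta_i\|_p$ is negligible. Any later evolution costs a tame factor.\epf

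We now mark a site, in two versions labelled $j=1,2$. Put
\[
\Gamma_t^x(z,z')=T'_t(x,z)\,\zeta(0,x)\,T_{0,t}(x,z'),\qquad V_t(x)=|\Gamma_t^x|,\qquad V_t=V_t(0).
\]
For $j=2$, $T'_t$ is the time reflection of $T_{0,t}$. This describes a site in the bulk. For $j=1$, $T'_t=P^t$, and in layer $0$ we replace $\beta^2$ by a single variable uniform on $[0,\beta^2]$. This describes a site in the first disordered layer, and independence is understood conditionally on that variable. Define
\[
R(h,t)=\sum_{x\in B_h}\frac{V_t(x)}{V_t},\quad\rho_h=R(h-\Delta,t_h)^{p-2},\quad Y_h=\log V_{t_h}-h,\quad A_j(h)=\E[V_{t_h}^p\rho_h].
\]
We think of $\rho_h\in(0,1]$ as the survival weight of the mark and of $Y_h$ as its height.

An event $F$ that depends on the layers $|k|\le t\le L$ is {\it exceptional} if $\E[V_t^p;F]=\nn$. The choice of $t$ does not matter, because $M(L)$ is tame. If $\|U\|_p=\nn$, then $|U|\le\nn V_t$ off an exceptional event. By Lemma 1, exceptional events contribute negligibly to the tilted moments of $Y_h$.

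\lem4 {\it For $t_{h+\Delta}\le t\le L$,}
\begin{equation}
\Big\|\Gamma_t^0-R(h,t)^{-1}\sum_{x\in B_h}\Gamma_t^x\Big\|_p=\nn.\label{ratio}
\end{equation}
{\it For given $h\le h'$ and $t\le t'\le L$, the following hold off an exceptional event:}

(a) $R(h,t')=(1+\nn)R(h,t)$, {\it if} $t\ge t_{h+\Delta}$;

(b) $R(h,t)\ge e^{h-\Lambda}/V_t$;

(c) $R(h',t)\le R(h,t)+e^{h'+\Lambda}/V_{t_{h-\Delta}}+\nn$, {\it if} $t\ge t_{h-\Delta}$, {\it and the last error is at most} $e^{-\ell}$;

(d) $V_{t'}\ge e^{-\Lambda}V_t$ {\it and} $-\Lambda\le\log V_t\le\Delta M(t)$.

\pf Write $\Gamma^B=\sum_{x\in B_h}\Gamma_t^x$. Condition on the layers $k\le0$ and apply Lemma 3 for each $z$. This replaces $\Gamma_t^0(z,\cdot)$ by $\alpha(z)\Gamma^B(z,\cdot)$, where $\alpha(z)$ is the ratio of their masses. Replacing $\alpha(z)$ by $1/R$ costs the $\ell^1$ distance between the $z$ marginals of $\Gamma_t^0$ and $\Gamma^B/R$. This is negligible, by Lemma 3 in reverse time if $j=2$, and by smoothness of $P^t$ if $j=1$. This proves Eq.~\eqref{ratio}. Propagating it to time $t'$ gives (a).

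The probability that $\sum_{B_h}V_t(x)<e^{h-\Lambda}$ is negligible, by the negative moments. This event is decreasing in $\omega$, so the Harris inequality gives (b). Part (d) follows from the definition and Lemma 1.

For (c), put $s=t_{h-\Delta}$ and $U=\sum_{B_{h'}\setminus B_h}V_t(x)$. Confine all paths during $[-s,0]$ and $[0,s]$. The confined variables $U^\circ$ and $V_s^\circ$ depend on disjoint sets of sites. Hence
\[
\E[V_t^p;\,V_t\le2e^{-h'-\Lambda}V_s^\circ U^\circ]\le Ce^{-p(h'+\Lambda)}\,\E V_s^p\;\E U^p=\nn.
\]
Off an exceptional event $V_s\le2V_s^\circ$ and $U-U^\circ\le e^{-\ell}V_t$, which gives (c).\epf

In terms of $\rho$ and $Y$, we have for $h\le h'$, off exceptional events,
\begin{equation}
\rho_{h'}\le\rho_h+\nn;\qquad\rho_{h'}=\rho_h+\nn\ \text{ if }Y_{h-2\Delta}\ge h'-h+3\Delta;\qquad\rho_h=\nn\ \text{ if }Y_h\le-2\Delta.\label{rules}
\end{equation}
So the mark keeps its weight while it is high, and loses it when its height becomes negative.

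The version $j=1$ governs the moments. Switch on the variance of layer $k$ continuously. For smooth $\phi$, It\^o's formula gives
\begin{equation}
\E\phi(S_{k-1,n})-\E\phi(S_{k,n})=\frac{\beta^2}2\sum_x\E\big[\phi''(\mathcal S)P_k(x)^2V_{n-k}(x)^2\big],\qquad\mathcal S=\sum_yP_k(y)V_{n-k}(y).\label{ito}
\end{equation}
Translate $x$ to the origin and write $\mathcal S=P_k(x)V_{n-k}R_{k,x}$, so that $R_{k,x}\ge1$. For $\phi(s)=s^a$ the summand is $a(a-1)P_k(x)^a\E[V_{n-k}^aR_{k,x}^{a-2}]$.

Let $u=\frac d2\log k$ and $t_{u+\Lambda}\le n\le L$. By Eq.~\eqref{gap}, $\|V_n-V_{n-k}\|_p=\nn$. The local central limit theorem gives $k\sum_xP_k(x)^p=c_d+\nn$, with a negligible contribution from $|x|>\sqrt{k\Lambda}$. For $|x|\le\sqrt{k\Lambda}$ and $h\le u$ it also gives, off exceptional events and at horizon $n-k$,
\[
(1-\nn)R(h-\Delta)\le R_{k,x}\le(1+\nn)R(h-\Delta)+e^{C\Lambda}\,[R(u+\Delta)-R(h-\Delta)].
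\]
By Lemma 4,
\begin{equation}
R_{k,x}^{p-2}\le\rho_h+\nn,\qquad\text{with equality up to $\nn$ if }Y_{h-2\Delta}\ge u-h+4\Delta.\label{sand}
\end{equation}
For $|x|\le\sqrt k$ the factor $e^{C\Lambda}$ can be replaced by a constant. Then $R_{k,x}^{p-2}\ge c\rho_{u+2\Delta}-\nn$, provided $n\ge2t_{u+2\Delta}$.

Let $\varkappa\in\{1,\log\ell\}$ be such that $M^c[h]\ge ch/\varkappa$ on the scales considered. By (A), $\varkappa=\log\ell$ is allowed. We shall see that $\varkappa=1$ is allowed too.

\lem5 {\it We have $A_1(h)\le C\varkappa/\ell$. If $h'\ge h+\Delta$, then both $\log(M[h']/M[h])$ and $\log G_p(t_h,t_{h'})$ are at most $C\varkappa(h'-h)/\ell$.}

\pf By averaging and Eq.~\eqref{fact}, it suffices to treat $\beta=\beta_c$, $h=\ell$ and $h'=\ell+\Delta$. Write $G_a(u)=G_a(t_u,L)$ and $F_a(u)=\E[V_L^a\rho_u]$. Summing Eq.~\eqref{ito} gives, for $a\in\{p,p'\}$ and $u'\ge u+1$,
\begin{equation}
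c(u'-u)F_a(u'+3\Delta)-\nn\le G_a(u)-G_a(u')\le C(u'-u)F_a(u)+\nn.\label{slope}
\end{equation}
By Eq.~\eqref{fact} and Lemma 1, $G_{p'}(\ell/4)\le C\varkappa$. So $F_{p'}(u)\le C\varkappa/\ell$ for $u\ge\ell/3$. Likewise $F_p(2\ell)\le CG_p(u)/\ell$ for $u\le3\ell/2$.

Let $u\in[\ell/2,3\ell/2]$ and $u^-=u-2\Delta$. By Eq.~\eqref{rules}, $\rho_u\le\rho_{2\ell}+\rho_{u^-}\one\{Y_{u^-}\le2\ell\}+\nn$. On the last event $V_{t_{u^-}}^p\le CV_{t_{u^-}}^{p'}$. So Eq.~\eqref{cut} and averaging give
\[
F_p(u)\le F_p(2\ell)+CG_p(u-3\Delta)F_{p'}(u^-)+\nn\le C\varkappa\,G_p(u-3\Delta)/\ell.
\]
The numbers $\gamma_i=G_p(\ell/2+3i\Delta)$ thus satisfy $\gamma_i-\gamma_{i+1}\le\epsilon\gamma_{i-1}$, with $\epsilon=C\varkappa\Delta/\ell$. They are tame and at least one, so $\gamma_{i-1}\le2\gamma_i$ for some $i\le\Delta$. By induction $\gamma_{i+1}\ge(1-2\epsilon)\gamma_i$ from there on.

The bounds on $M$ and $G_p$ now follow from Eq.~\eqref{fact}. The bound on $A_1$ follows from $F_p(\ell)\ge A_1(\ell)G_p(\ell+\Delta)-\nn$, which holds by averaging.\epf

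We can now separate the scales. Let $t=t_h$, $N\ge t_{h+\Delta}$ and $\bar S=S_{t_{h+\Lambda},N}$. By Eq.~\eqref{fact} and Lemma 5, $\E(S^y)^p\le(1+\tO(1/\ell))\E\bar S^p$. So Eq.~\eqref{mart} gives $\|S^y-\bar S\|_p=\tO(\eta^2)\|\bar S\|_p$ for even $|y|\le r\sqrt t$.

Let ${\bf S}$ be a product of $j$ independent copies of $\bar S$. Let $Z\in[0,1]$ depend on the layers $|k|\le t$, and let $|f|,|f'|\le1$. Applying Eq.~\eqref{cut} on each side of the mark, and then H\"older's inequality, gives
\begin{equation}
\frac{\E[V_N^pZf(\log(V_N/V_t))]}{\E{\bf S}^p}=\E[V_t^pZ]\Big(\frac{\E[{\bf S}^pf(\log{\bf S})]}{\E{\bf S}^p}+\tO(\eta^2)\Big)+\nn.\label{indep}
\end{equation}

Define $Q[Z]=\lim_N\E[V_N^pZ]/\E V_N^p$ along a subsequence. The densities on the layers $|k|\le t$ are bounded by $V_t^p$, so a diagonal argument gives a consistent family of probability laws. Taking $f=1$ in Eq.~\eqref{indep},
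\begin{equation}
Q[Z]=(1+\tO(\eta^2))\,\E[V_t^pZ]/\E V_t^p+\nn.\label{Q}
\end{equation}
So under $Q$ the increment $\xi=\log(V_{t_{h'}}/V_{t_h})$ is independent of the smaller scales, up to the errors in Eq.~\eqref{indep}. We say that there is a {\it jump} in $[h,h']$ if $\xi\ge3$. From $\E[\bar S^p;\bar S>2]\le C(\E\bar S^p-1)$ and Lemma 5,
\begin{equation}
Q[Z;\text{jump in }[h,h']]\le Q[Z]\big(C\varkappa(h'-h)/\ell+\tO(\eta^2)\big)+\nn.\label{jump}
\end{equation}

The next lemma is the renormalization step. From here on $\ell$ is a power of two.

\lem6 (i) $M^c[\ell]\asymp\ell$.

(ii) $A_1(\ell)\le(CM_\infty/\ell+o(1))/\ell$, {\it and} $A_2^c(\ell)\le C\ell$.

(iii) {\it Let $\mathcal G=\{Y_{\ell-2\Delta}\ge c\ell,\ Y_\ell\le C\ell,\ R(\ell-\Delta,t_\ell)\le e^\Delta\}$. If $\beta$ is close to $\beta_c$ and $C\le\ell\le cM_\infty$, then $\E[V_{t_\ell}^p\rho_\ell;\mathcal G]\ge c\ell^{2j-3}$.}

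\pf Cut each block $[\ell,2\ell]$ into equal steps $[h,h']$ of length $D\in[\ell^{3/4},2\ell^{3/4}]$. Put $h^-=h-2\Delta$ and
\[
\theta(h)=Q[\rho_h],\qquad\sigma(h)=Q[\rho_hY_h],\qquad\lambda(h)=Q[\rho_{h^-};Y_{h^-}\le2D].
\]
Write $M=M[h]$, $g=1/M$ and $\bar M=M+\ell$. With $\bar S=S_{t_{h+\Lambda},t_{h'}}$, put $v=\E[\bar S^p\log\bar S]/\E\bar S^p$. By Lemma 1, all logarithms may be truncated at $\tO(\bar M)$ at negligible cost. In particular $v=\tO(\bar M)(\E\bar S^p-1)+\nn=\tO(\eta\bar M)$. Equations \eqref{indep} and \eqref{Q} give
\begin{equation}
Q[Z(Y_{h'}-Y_h)]=Q[Z]\big(jv-D+\tO(\eta^2\bar M)\big)+\nn.\label{drift}
\end{equation}

A mark counted in $\lambda$ has negligible weight at scale $h+3D$, unless there is a jump. So $\lambda\le2[\theta(h^-)-\theta(h+3D)]+\nn$. The sum of $\lambda$ over the steps from $h$ to the end of the block is therefore at most $C\theta(h^-)+\nn$.

By Eq.~\eqref{rules}, $\rho_h-\rho_{h'}$ is negligible unless $Y_{h^-}\le2D$ and $Y_h\ge-2\Delta$. In that case $|Y_{h'}|\le2D$ unless there is a jump in $[h^-,h']$. So $Q[(\rho_h-\rho_{h'})Y_{h'}]=\tO(\eta\bar M\lambda)+\nn$, and
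\begin{equation}
\sigma(h')-\sigma(h)=\theta\,(jv-D)+\tO\big(\eta\bar M(\lambda+\eta\theta)\big)+\nn.\label{r1}
\end{equation}

Consider $j=1$ first. Lemma 5 gives $\theta=\tO(g/\ell)$, and so $\sigma=\tO(M\theta)+\nn=\tO(1/\ell)$. Put $\mathcal E=\lambda+\eta g/\ell$. Sum Eq.~\eqref{ito} over $t_{h+\Lambda}<k\le n=t_{h'}$, first for $\phi(s)=s^p$ and then for $\phi(s)=s^p\log s$. By Lemma 5, the layers beyond $t_{h'-\Delta}$ contribute $\tO(1/\ell)$ and $\tO(\bar M/\ell)$ respectively.

In the other layers Eq.~\eqref{sand} replaces $R_{k,x}^{p-2}$ by $\rho_h$, except for marks counted in $\lambda$. Also $\log\mathcal S=Y_{h'}+O(D)$ when $|x|\le\sqrt{k\Lambda}$ and $R_{k,x}\le e^\Delta$, and the remaining terms are negligible. Using Eqs.~\eqref{Q} and \eqref{drift}, and $g(h)/g(h')=(1+\tO(1/\ell))\E\bar S^p$, we obtain
\begin{equation}
g(h')-g(h)=-\kappa D\theta+\tO(D\mathcal E),\qquad gv=\kappa D\sigma+\tO(D\bar M\mathcal E).\label{r2}
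\end{equation}
The same constant $\kappa=p(p-1)\beta^2c_d\,\E\zeta(0,0)^p/d$ appears in both equations.

The recursion conserves $I=g(\kappa\sigma-g/2)$ to leading order. Indeed, if $\delta$ denotes the change over one step,
\[
\delta I=g\kappa\,\delta\sigma+(\kappa\sigma-g)\,\delta g+\delta g\,(\kappa\,\delta\sigma-\delta g/2).
\]
By Eqs.~\eqref{r1} and \eqref{r2}, the first two terms have leading parts $\pm\kappa D\theta(\kappa\sigma-g)$, which cancel. All remaining terms are $\tO(\eta g\bar M\mathcal E)$. As $h\to\infty$, $I\to-1/(2M_\infty^2)$. Sum the errors from $h$ to infinity, using the bound on $\sum\lambda$. This gives $I(h)-I(\infty)=\tO(\eta g^2\bar M/\ell)$, that is,
\begin{equation}
2\kappa M\sigma=1-(M/M_\infty)^2+\tO(\eta\bar M/\ell).\label{cons}
\end{equation}
Hence $2v-D=-D(M/M_\infty)^2+\tO(DM\bar M\mathcal E)$. By Lemma 5, $M$ changes by a bounded factor over a range $\ell/\log\ell$. Summing over such ranges,
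\begin{equation}
\sum_{\text{steps in }[\ell,2\ell]}\big|2v-D+D(M/M_\infty)^2\big|=\tO\big(\eta(M[2\ell]+\ell)\big).\label{half}
\end{equation}

At $\beta_c$ we have $M_\infty=\infty$. Equations \eqref{drift} and \eqref{half} then give $Q[\log V_{t_\ell}]=\ell/2+o(M[\ell]+\ell)$. The left side is of order $M[\ell]$, by Eq.~\eqref{Q} and the remark after Lemma 1. This proves (i). From now on $\varkappa=1$ and $\bar M\asymp\ell$ for all $\beta$.

The same computation shows that $M[\ell]\asymp\ell$ whenever $\ell\le cM_\infty$. Applied to the single block $[\ell/2,\ell]$, it gives $1-(M[\ell]/M_\infty)^2\le CM_\infty/\ell+o(1)$.

Now let $j$ be arbitrary, and let $\ell^{3/4}\le y\le\ell/2$. A mark with $Y_\ell\le y$ survives to scale $2\ell$ only if there is a jump in $[\ell,\ell+2y]$. Apply Eq.~\eqref{jump} to dyadic ranges of $Y_\ell$. This gives
\begin{equation}
\ell\,\theta(2\ell)\le C\big(\sigma(\ell)+\ell^{3/4}\theta(\ell)\big)+\nn.\label{surv}
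\end{equation}
For $j=1$, this and Eq.~\eqref{cons} prove the first part of (ii).

For $j=2$, Eq.~\eqref{half} says that the height has almost no drift. Put $\sigma_i=\sigma(2^i)$ and $u_i=2^i\theta(2^i)$. Equations \eqref{r1}, \eqref{half} and \eqref{surv} give
\begin{equation}
|\sigma_{i+1}-\sigma_i|\le C\big(2^{-i/5}+4^iM_\infty^{-2}\big)u_{i-1}+\nn,\qquad u_{i+1}\le C_1\sigma_i+C2^{-i/4}u_i+\nn.\label{dy}
\end{equation}
The running maximum of $1$, $|\sigma_i|$ and $u_i/(2C_1)$ grows at step $i$ by a factor at most $1+C(2^{-i/5}+4^iM_\infty^{-2})$. So $\sigma_i$ and $u_i$ are bounded while $2^i\le M_\infty$. With Eq.~\eqref{Q}, this completes (ii).

At $\beta_c$, $\sigma_i$ has a limit $\sigma_\infty$. If $\sigma_\infty\le0$, Eq.~\eqref{dy} would give $\sup_{k\ge i+1}u_k\le C2^{-i/5}\sup_{k\ge i-1}u_k+\nn$. Then $A_2$ would decay faster than any power of $\ell$. But $A_2\ge A_1$ by averaging, and $A_1\ge\ell^{-1-o(1)}$ by Eq.~\eqref{cons} and $\sigma=\tO(M\theta)+\nn$. Hence $\sigma_\infty>0$.

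Fix a large $i_0$. By Eq.~\eqref{Q}, $\sigma_{i_0}$ is within $2^{-i_0/3}$ of a continuous function of $\beta$. So $\sigma_{i_0}\ge\sigma_\infty/2$ for $\beta$ near $\beta_c$. By Eq.~\eqref{dy}, $\sigma_i\ge\sigma_\infty/4$ for $2^{i_0}\le2^i\le cM_\infty$.

In the range of (iii) we now have $\sigma\asymp\ell^{j-2}$ and $\theta\le C\ell^{j-3}$, for both values of $j$. Lemma 1 gives $Q[|Y_{2\ell}-Y_\ell|^3]\le C\ell^3$. So Eq.~\eqref{indep} and Minkowski's inequality give
\[
Q[\rho_{2\ell}|Y_{2\ell}|^3]^{1/3}\le Q[\rho_\ell|Y_\ell|^3]^{1/3}+C\ell\,\theta(\ell)^{1/3}+\nn.
\]
Thus $Q[\rho_\ell|Y_\ell|^3]\le C\ell^j$. It follows that half of $\sigma$ comes from heights in some interval $[c\ell,C\ell]$. These marks have weight at least $c\ell^{j-3}$. Excluding a jump in $[\ell-2\Delta,\ell]$, and excluding $R>e^\Delta$, costs $o(\ell^{j-3})$. Multiplying by $\E V_{t_\ell}^p\asymp\ell^j$ proves (iii).\epf

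We return to the chain tied at the origin. Fix $a\in(1,p)$, on which constants may now depend, and define
\[
\Theta_j(k,n)=\sum_x\E\big[W_n(k,x)^2(1+W_n)^{a-2}\big].
\]
For $j=2$ the weights are the original ones. For $j=1$ they are those of Eq.~\eqref{ito}, so that
\[
\Phi(\ell,n):=\E(1+S_{t_\ell,n})^a-2^a=\tfrac12a(a-1)\beta^2\sum_{t_\ell<k\le n}\Theta_1(k,n).
\]
For the upper bound we restart the chain at time $m=\lfloor k/2\rfloor$. Put $m'=\lfloor m/3\rfloor$ and $\bar\nu(y)=P_m(y)W^*_{m'}(m,y)$. From here on $W^\nu$ and $W^\nu(k,x)$ refer to the chain started from $\nu$ at time $m$ and ending at time $n$. Define
\[
\Psi_{k,n}=\sup_{0\le\nu\le\bar\nu}\sum_xW^\nu(k,x)^2(1+W^\nu)^{a-2}.
\]
By averaging, $\Theta_j$ and $\E\Psi$ increase with $n$.

\lem7 {\it Under the hypotheses of Lemma 6}(iii){\it, and for $n\ge t_{C\ell}$,}
\begin{equation}
\sum_{t_\ell<k\le n}\Theta_j(k,n)\ge c\ell^{2j-3}.\label{low}
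\end{equation}
{\it For all large $\ell$,}
\begin{equation}
\sum_{t_\ell<k\le t_{2\ell}}\sup_n\Theta_1(k,n)\le CA_1(\ell/2)+\nn,\qquad
\sum_{t_\ell<k\le t_{2\ell}}\sup_n\E\Psi_{k,n}\le CA_2(\ell/2)+\nn.\label{up}
\end{equation}

\pf Put $t=t_\ell$ and $Z=\sum_{B_{\ell-\Delta}}V_t(y)$. On $\mathcal G$, off an exceptional event, Lemma 4 gives $e^{(1+c)\ell}\le Z\le e^{C\ell}$ and $\sum_{B_{\ell+\Delta}}V_t(y)\le2Z$.

Fix $k\le n/2$ with $k^{d/2}\in[e^{(1+c)\ell},e^{C'\ell}]$, and an accessible site $|x|\le\sqrt k$. Average all layers outside $[k-t,k+t]$, and translate $(k,x)$ to the origin. After confinement, the weight through the mark is at least $ck^{-d/2}V_t$. The total weight is at most $Ck^{-d/2}Z+U$, where $U$ comes from the paths outside $B_{\ell+\Delta}$ at time $0$. The confined $U$ has mean at most one, and is independent of the confined variables that define $Z$ and $\mathcal G$. So this site contributes at least
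\[
ck^{-d}\,\E[V_t^2;\,\mathcal G,\ Z^{2/d}\le k\le2Z^{2/d}]-\nn k^{-dp/2}.
\]
Summing over $x$ and $k$ gives $c\E[V_t^2Z^{p-2};\mathcal G]-\nn$. Since $V_t^2Z^{p-2}=V_t^p\rho_\ell$, Eq.~\eqref{low} follows.

For the upper bound take $n\ge2k$ and $t=t_{\ell/2}$. Let $R_x$ be the translate of $R=R(\ell/2-\Delta,t)$ to $(k,x)$. Propagate the absolute value of the error in Eq.~\eqref{ratio} back to $\bar\nu$ and forward to time $n$, and call the result $e_x$. For every $\nu\le\bar\nu$,
\[
W^\nu(k,x)\le\min\{W^{\bar\nu}(k,x),W^\nu/R_x\}+\min\{e_x,W^\nu\}.
\]
Let $\psi(y)=(1+y)^a-1-ay$, which is convex and of order $\min\{y^2,y^a\}$. Then
\[
\Psi_{k,n}\le C\sum_x\big[R_x^{-2}\psi\big(R_xW^{\bar\nu}(k,x)\big)+e_x^{p'}\big].
\]
After translation, $W^{\bar\nu}(k,x)=\sum_yP_m(x+y)\pi(y)$. Here $\pi$ does not depend on $x$, and $|\pi|$ is the partition function through the mark with two free ends. Apply Jensen's inequality to $\pi/|\pi|$ and sum over $x$. Then extend both ends to infinity, which increases the mean by convexity. The same steps, with Eq.~\eqref{ratio} and $M_{p'}(\infty)\le C\ell$, bound the terms $e_x$. We get
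\[
\E\Psi_{k,n}\le C\sum_x\E\big[R^{-2}\psi(RV_\infty P_m(x))\big]+\nn/k.
\]

For $z>0$ we have $\sum_x\psi(zP_m(x))\le C\min\{z^2m^{-d/2},z^am^{-d(a-1)/2}\}$. The sum of this over $m\le t_{2\ell}$ is at most $Cz^{p'}$. So the block contributes at most $C\E[\rho_{\ell/2}V_\infty^{p'}]+\nn$. By Eq.~\eqref{fact}, Lemma 1, Lemma 6(i) and averaging, $G_{p'}(t_{\ell/2-\Lambda},\infty)\le C$. Equation \eqref{cut} and the bound $V_t^{p'}\le eV_t^p+e^{-\ell}$ now give $CA_2(\ell/2)+\nn$.

For $\Theta_1$ the proof is the same, with $\nu=\bar\nu=P_m$ and no disorder before layer $k$.\epf

Summing over blocks, Lemmas 5--7 give
\begin{equation}
\sup_n\Phi(\ell,n)\le\frac{\min\{C,\ CM_\infty/\ell+o(1)\}}{\ell},\qquad\Phi^c(\ell,t_{C\ell})\ge\frac c\ell.\label{Phi}
\end{equation}

Small values of the partition function must still be controlled. Let $t_\ell<k\le t_{2\ell}$. Call a probability $\mu$ {\it diffuse} if $|\mu|_{p'}^{p'}\le k^{-1/2}$. For such $\mu$, Eq.~\eqref{gap} with $w\approx k^{1/4}$ and Eq.~\eqref{Phi} give $\E|W^\mu-1|\le C\ell^{-1/2}$. By Eq.~\eqref{ehr}, $\PP(\log W^\mu\le-s)\le e^{-c\ell s^2}$ for $s\ge\log2$.

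The contact probability $J^\mu$ at time $k$ is at most $\sum_x(W^\mu(k,x)/W^\mu)^{p'}$. Here $W^\mu(k,x)$ increases with $\omega$ and $1/W^\mu$ decreases. The Harris inequality and Lemmas 1 and 2 therefore give
\begin{equation}
\E J^\mu\le(\text{tame})/k\ \text{ for all }\mu,\qquad\E[J^\mu;W^\mu<1/2]\le\nn/k\ \text{ for diffuse }\mu.\label{small}
\end{equation}
By averaging, the inputs of this argument hold for all $\beta\le\beta_c$.

\medskip\noindent{\it Proof of the Theorem.} Put $\chi_a(n)=\sum_{k\le n}\E[W_n^aJ_{k,n}]$, so that $\chi_0(n)=nq_n$. For $a\in(1,p)$, each term increases with $n$ and with $\beta$, and
\begin{equation}
\frac{\partial M_a(n)}{\partial(\beta^2)}=\tfrac12a(a-1)\chi_a(n).\label{der}
\end{equation}

We begin with the upper bound at $\beta_c$. Put $H_k=\sup_n\E[W_n^aJ_{k,n}]$, which is at most $M_a(\infty)<\infty$. Let $\nu=\min\{\hat W_m/W_{m'},\bar\nu\}$ if this measure has mass in $[1/2,2]$ and is diffuse once normalized. Otherwise let $\nu=0$. By (C) and Lemma 2, the mass of $\nu'=\hat W_m-W_{m'}\nu\ge0$ tends to zero in probability. It is at most $W_m$, so it also tends to zero in $L^a$.

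The functional $\mathcal F(\nu)=\sum_xW^\nu(k,x)^2(W^\nu)^{a-2}$ is convex and homogeneous of degree $a$. Hence
\[
\mathcal F(\hat W_m)\le2W_{m'}^a\mathcal F(\nu)+2\mathcal F(\nu'),\qquad\E\mathcal F(\nu')\le\E|\nu'|^aH_{k-m}.
\]
If $W^\nu\ge|\nu|/2$, then $\mathcal F(\nu)\le C\Psi_{k,n}$, which is independent of $W_{m'}$. Equation \eqref{small} handles the complement. Thus
\[
H_k\le C\sup_n\E\Psi_{k,n}+\nn/k+o(1)H_{\lceil k/2\rceil}.
\]
Sum over $k$ and absorb the last term. By Eq.~\eqref{up} and Lemma 6(ii), the block $[\ell,2\ell]$ contributes at most $C\ell$. Therefore
\begin{equation}
\chi_a^c(n)\le C\log n.\label{crit}
\end{equation}

Next let $u=\beta_c^2-\beta^2>0$ be small. Equations \eqref{cut} and \eqref{Phi} give $M_a^c(\infty)-M_a^c[\ell]\le C/\ell$. For $n\ge t_\ell$, Eqs.~\eqref{der} and \eqref{crit} give
\[
cu\,\chi_a(n)\le M_a^c(n)-M_a(n)\le M_a^c(\infty)-M_a[\ell]\le C/\ell+Cu\ell.
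\]
Choosing $\ell\asymp u^{-1/2}$ yields $\chi_a(n)\le Cu^{-1/2}$ for all $n$.

For the lower bound we locate the end of the critical range. By averaging and Eq.~\eqref{crit}, the derivative of $\Phi(\ell,t_{C\ell})$ in $\beta^2$ is at most $C\ell$. So Eq.~\eqref{Phi} gives
\[
c-Cu\ell^2\le CM_\infty/\ell+o(1).
\]
Taking $\ell$ to be a small multiple of $u^{-1/2}$ shows that $M_\infty\ge cu^{-1/2}$. Now apply Eq.~\eqref{low} with $j=2$ and with $\ell$ a small multiple of $\min\{\log n,u^{-1/2}\}$. Since $\chi_a(n)\ge\sum_k\Theta_2(k,n)$, we obtain
\begin{equation}
\chi_a(n)\asymp\min\{\log n,u^{-1/2}\},\qquad1<a<p.\label{chia}
\end{equation}
This includes $u=0$. When the right side is bounded, Eq.~\eqref{chia} follows from monotonicity and $J_{1,n}\ge1/(2d)$. So it holds for all $\beta\le\beta_c$ and $n\ge2$.

It remains to remove the weight $W_n^a$. We have $J_{k,n}=J^{\mu_m}$. By Lemma 2 and the negative moments, $\mu_m$ is diffuse except with probability $O(k^{-c})$. On $\{W^\mu\ge1/2\}$ we have $J^\mu\le2^a\mathcal F(\mu)$. So Eq.~\eqref{small} and convexity give
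\[
\E J_{k,n}\le C\E[W_n^aJ_{\lceil k/2\rceil,n}]+\nn/k.
\]
The errors are summable in $k$, so $\chi_0\le C\chi_a+C$. Conversely, for $1<a<a'<p$, H\"older's inequality gives $\chi_a\le\chi_0^{1-a/a'}\chi_{a'}^{a/a'}$. With Eq.~\eqref{chia}, these two bounds prove Eq.~\eqref{main}.\epf

The result has a simple physical reading, which we offer only as a heuristic. At $T_c$, Eq.~\eqref{Phi} suggests that a fraction $1/\ell$ of the samples contains a trap on a scale of order $\ell$ that is deep enough to capture both chains. Such a trap is built from many smaller ones and holds about $\ell^2$ contacts. The product of these two factors is the logarithm in Eq.~\eqref{main}. On this picture a mutual repulsion $v_0$ should enter through $v_0(\log n)^2$, just as the temperature enters through $(\beta_c-\beta)(\log n)^2$. We have proved the order of the linear response only.

In summary, for every $d\ge3$ the overlap at $T_c$ is of order $(\log n)/n$. The one loop value of $\Sigma$ in Ref.~\cite{muk} is correct for $d=3$ up to this logarithm, and the exponent does not change with $d$. Above $T_c$ the mean number of contacts saturates at order $(\beta_c-\beta)^{-1/2}$. Lemma 6(i) also gives $\E W_n^{1+2/d}\asymp\log n$ at $\beta_c$, as conjectured in Ref.~\cite{near}. We have not determined the amplitudes, and we have not treated non-Gaussian media or $T<T_c$.

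\begin{thebibliography}{99}
\bibitem{mez} M. M\'ezard, J. Phys. France {\bf 51}, 1831 (1990).
\bibitem{muk} S. Mukherji, {\it Overlap, disorder and directed polymers: a renormalization group approach}, arXiv:cond-mat/9312004.
\bibitem{mb} S. Mukherji and S. M. Bhattacharjee, Phys. Rev. B {\bf 53}, R6002 (1996).
\bibitem{weak} J. Z. Imbrie and T. Spencer, J. Stat. Phys. {\bf 52}, 609 (1988); E. Bolthausen, Commun. Math. Phys. {\bf 123}, 529 (1989); F. Comets and N. Yoshida, Ann. Probab. {\bf 34}, 1746 (2006).
\bibitem{sharp} S. Junk and H. Lacoin, arXiv:2402.02562 and arXiv:2502.04113.
\bibitem{lac} H. Lacoin, {\it The localization transition for the directed polymer in a random environment is smooth}, arXiv:2505.13382.
\bibitem{near} S. Junk and H. Lacoin, {\it The near-critical behavior for directed polymers in dimensions $d\ge3$}, arXiv:2612.34815.
\bibitem{dr} P. Collet, J.-P. Eckmann, V. Glaser and A. Martin, Commun. Math. Phys. {\bf 94}, 353 (1984); B. Derrida and M. Retaux, J. Stat. Phys. {\bf 156}, 268 (2014).
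\bibitem{chen} X. Chen, V. Dagard, B. Derrida, Y. Hu, M. Lifshits and Z. Shi, {\it The Derrida--Retaux conjecture on recursive models}, arXiv:1907.01601.
\bibitem{llt} S. Junk and H. Lacoin, {\it Local limit theorem for directed polymers in a random environment in the full weak disorder regime}, arXiv:2611.02998.
\bibitem{mart} B. von Bahr and C.-G. Esseen, Ann. Math. Statist. {\bf 36}, 299 (1965); \'E. Ricard and Q. Xu, Ann. Probab. {\bf 44}, 867 (2016); D. L. Burkholder, Ast\'erisque {\bf 157--158}, 75 (1988).
\bibitem{ehr} A. Ehrhard, Math. Scand. {\bf 53}, 281 (1983); G. Paouris and P. Valettas, Ann. Probab. {\bf 46}, 1441 (2018).
\bibitem{tail} S. Junk and H. Lacoin, {\it The tail distribution of the partition function for directed polymers in the weak disorder phase}, arXiv:2405.04335.
\end{thebibliography}
\end{document}
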